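# Energy conservation and propagation of moments for the Vlasov–Poisson system on three-dimensional manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded weak solutions with finite energy of the three-dimensional Vlasov–Poisson system. The position space is $\mathbb R^3$ or any compact Riemannian manifold, with specular reflection if there is a boundary. A bounded external magnetic field is allowed. We prove that every such solution conserves its energy and propagates the momentum moments of all orders $k>2$. The boundary need not be convex. As a consequence, smooth compactly supported data give global smooth solutions on every closed three-manifold. The proof uses, for pairs of particles, a localization resembling the one that Nier, Sang and White introduced for geometric Kramers–Fokker–Planck operators.

## 1 Introduction

### 1.1 Background and Motivations

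The Vlasov–Poisson system describes particles moving in the Coulomb or Newton field that they create. For bounded data with finite energy in $\mathbb R^3$, global weak solutions were constructed by Arsen'ev [Ars], see also [HoHu]. The construction gives only an inequality for the energy. Whether equality holds is an old question: see the survey [Rei], and [WuZh] for sufficient conditions. The difficulty is that the energy places the current in $L^{5/4}$ and the field in $L^{15/4}$, which does not make their product integrable.

More is known for better data. Global classical solutions in $\mathbb R^3$ are due to Pfaffelmoser [Pfa] and Schaeffer [Sch]. Lions and Perthame [LiPe1] constructed solutions that propagate the moments of order $k>3$, and Pallard [Pal] reached $k>2$.

These arguments use trajectories that are nearly straight, and the results are weaker in other geometries. On the flat torus classical solutions are global [BaRe], but moments were propagated for $k>14/3$ in [Pal] and for $k>3$ in [ChCh]. With specular reflection, weak solutions exist in general smooth domains [Mis][Fer], whereas the control of large velocities in [Guo][HwVe][CeIa] requires a half-space or a convex domain. Magnetic fields independent of the position are treated in [Reg]. Those that depend on it are treated in [BGIJ], in dimension two or with a screened interaction. To the best of our knowledge, the following have remained open:

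- energy conservation for all bounded solutions with finite energy, even in $\mathbb R^3$;
- the range $2<k\le3$ on the torus;
- propagation of moments in non-convex domains and on general three-manifolds.

We settle all three with one space-time estimate.

A similar localization appears in a linear problem. To prove subelliptic estimates on a cotangent bundle, Nier, Sang and White [NSW] first cut the momentum into dyadic shells, which the geodesic flow preserves. They then cut the base along a grid whose mesh depends on the shell, and compare the operator on each cell with a Euclidean model. We borrow the dyadic shells and the Euclidean comparison, and use a similar grid, for the transport operator of two particles. If the faster one has momentum of size $R$ and their relative momentum has size $S$, the mesh is a small multiple of $S/R$. On such a cell the metric can be frozen, and the cut-offs cost no more than the Christoffel symbols do. We do not need the normal coordinates of [NSW]. A Lipschitz metric is therefore enough, and a boundary can be removed by doubling, as in [Nie].

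Two other ingredients have well-known ancestors. Treating very close pairs separately, below a radius that depends on the momenta, goes back to [Sch] and [Pal]. See also [Sal] for momentum-dependent localization in this context. Our Euclidean estimate is a two-particle version of the multiplier method of [LiPe2], in the spirit of the interaction Morawetz and bilinear virial identities of [CKSTT][PlVe]. Unlike [Sch] and [Pal], we never take a supremum over characteristics. Each interaction is charged to the faster of the two particles, and the deflections caused by the field are absorbed in the quantity being estimated.

### 1.2 General Framework

Throughout, $(Q,g)$ is either the Euclidean space $\mathbb R^3$ or a smooth compact connected Riemannian manifold of dimension 3, whose smooth boundary $\partial Q$ may be empty. The distance is $r=r(q,q')$. Points of $X=T^*Q$ are written $x=(q,p)$ in canonical coordinates, $dx=dq\,dp$, and repeated indices are summed. We set
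$$|p|_q^2=g^{ij}(q)p_ip_j,\qquad \langle p\rangle=(1+|p|_q^2)^{1/2},\qquad \mathcal Y=g^{ij}p_j\,\partial_{q^i}-\tfrac12(\partial_{q^i}g^{jk})p_jp_k\,\partial_{p_i}.$$
For $q\in\partial Q$, the reflection $\mathcal R_q$ of $T^*_qQ$ reverses the conormal component. A prime indicates evaluation at a second point $x'=(q',p')$, so that $f'=f(t,x')$.

The interaction is given by a real symmetric kernel $G(q,q')$, of class $C^1$ off the diagonal, such that
$$|G|\le C_G\,r^{-1},\qquad |\partial_qG|\le C_G\,r^{-2}.\tag{1.1}$$
These bounds are classical for the Green function of the Laplacian, with the Dirichlet or Neumann condition if there is a boundary (see [Aub, Chapter 4], [GrWi]). In the closed and Neumann cases there is a neutralizing background. Either sign of $G$ is allowed. The magnetic field is a bounded measurable 2-form $B(t,q)$.

The Vlasov–Poisson system is $\partial_tf+\mathcal Lf=0$, where
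$$\mathcal L=\mathcal Y+(E_i+B_{ij}g^{jk}p_k)\partial_{p_i},\qquad E(t,q)=-\int_X\partial_qG(q,q')f'\,dx'.$$
The vector field $\mathcal L$ is divergence free. The moments, the majorant of the field and the energy are
$$M_k(t)=\int_X\langle p\rangle^kf\,dx,\qquad \Phi(t,q)=\int_X\frac{f'}{r^2}\,dx',\qquad \mathcal E(t)=\frac12\int_X|p|_q^2f\,dx+\frac12\iint Gff'\,dx\,dx'.$$

**Definition 1.1.** Let $0<T_*\le\infty$. A *weak solution* on $[0,T_*)$ is a measurable function $f\ge0$ such that
$$N=\sup_{t<T_*}\big(\|f(t)\|_{L^\infty}+M_2(t)\big)<\infty$$
and
$$\Big[\int_X\varphi f\,dx\Big]_0^T=\int_0^T\!\!\int_X(\mathcal L\varphi)f\,dx\,dt\tag{1.2}$$
for all $T<T_*$ and all compactly supported $\varphi\in C^1(X)$ with $\varphi(q,\mathcal R_qp)=\varphi(q,p)$ for $q\in\partial Q$.

The letters $C,c$ denote positive constants that depend only on $(Q,g)$, $C_G$, $\|B\|_{L^\infty}$ and $N$. Further dependence is shown by a subscript.

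### 1.3 Statement of the Main Result

**Theorem 1.2.** *Let $f$ be any weak solution on $[0,T_*)$, and let $T<T_*$.*

*(i) We have*
$$\int_0^T\!\!\int_X\langle p\rangle^{3/2}\,\Phi f\,dx\,dt\le C(1+T).\tag{1.3}$$

*(ii) The energy is conserved: $\mathcal E(T)=\mathcal E(0)$.*

*(iii) If $M_k(0)<\infty$ for some $k>2$, then*
$$M_k(T)\le C_k\,(1+M_k(0))\,(1+T)^{2(k-2)}.$$

**Corollary 1.3.** *Let $0\le f_0\in L^\infty(X)$ with $\int\langle p\rangle^2f_0\,dx<\infty$.*

*(a) There is a weak solution on $[0,\infty)$ with $f(0)=f_0$.*

*(b) If $M_k(0)<\infty$ for some $k>6$, the field $E$ of any such solution is bounded on bounded time intervals. If $f_0$ has bounded momentum support, then the momentum support and the spatial density stay bounded on bounded time intervals.*

*(c) Assume that $Q$ is closed, $\pm G$ is its Green function, $B$ is smooth and $f_0\in C_0^\infty(X)$. Then the weak solution is unique, and it is smooth on $[0,\infty)\times X$.*

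**Remark 1.4.** We do not prove uniqueness when there is a boundary. Nor do we claim that the exponent $3/2$ in (i) or the growth rate in (iii) is optimal.

### 1.4 Outline of the article

Section 2 removes the boundary and gathers the bounds that follow directly from Definition 1.1. Section 3 contains the dyadic partition, the grid and the freezing of the metric. The Euclidean multiplier is built in Section 4. In Section 5 the errors are summed and Theorem 1.2 is proved. Parts (b) and (c) of Corollary 1.3 are deduced in Section 6. Part (a), which is standard in flat geometry, is proved in Appendix A.

## 2 Reduction to a manifold without boundary

### 2.1 Doubling

Assume $\partial Q\neq\emptyset$. Glue two copies of $Q$ along the boundary, and use boundary normal coordinates as charts across it. This gives a smooth closed manifold $\hat Q$ with an involution $\iota$, equal to $q^1\mapsto-q^1$ near $\partial Q$. The lift of $\iota$ to $T^*\hat Q$ preserves $dx$ and equals $\mathcal R_q$ above $\partial Q$.

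Extend $g,E,B$ and $f$ so that they are $\iota$-invariant. Near $\partial Q$,
$$g=(dq^1)^2+\sum_{i,j\ge2}g_{ij}(|q^1|,q^2,q^3)\,dq^idq^j,$$
so the extended metric is Lipschitz. The vector field $\mathcal L$ is defined almost everywhere and is $\iota$-invariant.

If $\varphi\in C^1_0(T^*\hat Q)$, the restriction of $\varphi+\varphi\circ\iota$ to $X$ is admissible in Definition 1.1. Hence (1.2) holds on $T^*\hat Q$ for every such $\varphi$. The moments are doubled. The distance between two points of the same copy does not increase, so $\Phi$ does not decrease.

It is therefore enough to prove (i) and (iii) when $\partial Q=\emptyset$ and $g$ is Lipschitz. We assume this until the end of Subsection 5.3. The only information that we keep about $E$ is $|E|\le C_G\Phi$. Since $\mathcal Y\langle p\rangle=0$ and $B$ is antisymmetric,
$$\mathcal L\langle p\rangle=\langle p\rangle^{-1}g^{ij}p_iE_j,\qquad |\mathcal L\langle p\rangle|\le C_G\Phi\quad\text{a.e.}\tag{2.1}$$

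We fix finitely many charts $\Omega_a$ and closed sets $K_a\subset\Omega_a$ that cover $Q$, each $\Omega_a$ containing a uniform neighborhood of $K_a$. For $\mathbb R^3$ one chart is used. In a chart, $|\cdot|$ and $|\cdot|_\infty$ are the Euclidean and maximum norms. The charts are chosen so that the matrix $g^{-1}$ is bounded, uniformly positive and Lipschitz, and so that $r(q,q')$ is comparable to $|q-q'|$. We fix $\Gamma\ge1$ such that $|p|\le\Gamma\langle p\rangle$ in every chart.

### 2.2 First bounds and test functions

Let $\rho(t,q)$ be the integral of $f$ over $T_q^*Q$ for the Euclidean volume of this fiber. For every $P>0$, it is at most $CP^3$ plus $P^{-k}$ times the fiber integral of $\langle p\rangle^kf$. Optimizing in $P$ gives
$$\int_Q\rho^{(k+3)/3}\,d\mathrm{vol}\le C_kM_k.\tag{2.2}$$
In particular $\rho$ is bounded in $L^1\cap L^{5/3}$.

**Proposition 2.1.** *Let $\mathcal V\subset X$ be a measurable set that meets each fiber in a set of volume at most $V$. For all $t$, $q$ and $\delta>0$,*
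$$\int_{r\ge\delta}\frac{f'}{r^2}\,dx'\le C\delta^{-4/5},\qquad \int_{\mathcal V\cap\{r\le\delta\}}\frac{f'}{r^2}\,dx'\le CV\delta,\qquad \int_{\mathcal V}\frac{f'}{r^2}\,dx'\le CV^{4/9}.\tag{2.3}$$
*Moreover $\int_X\Phi f\,dx\le C$.*

*Proof.* The first bound is Hölder's inequality with $\rho\in L^{5/3}$ and $\int_{r\ge\delta}r^{-5}\le C\delta^{-2}$. The second follows from $f\le N$. Adding them with $\delta=V^{-5/9}$ gives the third. Finally, the kernel $r^{-2}1_{r\le1}$ is bounded in $L^{5/4}$ in each variable. Young's inequality then gives $\int\Phi f\le C(\|\rho\|_{5/3}^2+\|\rho\|_1^2)$. ∎

Let $\mathbb L=\mathcal L+\mathcal L'$ be the transport operator of a pair of particles.

**Proposition 2.2.** *The identity (1.2) holds for compactly supported Lipschitz functions $\varphi$. It also holds for $\varphi=\omega(\langle p\rangle)$ when $\omega$ is continuous, piecewise $C^1$ and constant near infinity. The identity*
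$$\Big[\iint\Psi ff'\,dx\,dx'\Big]_0^T=\int_0^T\!\!\iint(\mathbb L\Psi)ff'\,dx\,dx'\,dt\tag{2.4}$$
*holds when $\Psi$ is Lipschitz with compact support in $X\times X$, and also when $\Psi$ is a bounded Lipschitz function of $(q,q')$ alone.*

*Proof.* For $\Psi=\varphi_1(x)\varphi_2(x')$ with $\varphi_j\in C_0^1$, (2.4) is the product rule for absolutely continuous functions of time. Sums of such products are dense in $C^1_0(X\times X)$.

Compactly supported Lipschitz functions are reached by mollification. Indeed, the gradients converge boundedly almost everywhere, $f$ is bounded, and the coefficients of $\mathcal L$ are locally integrable.

In the remaining cases, take $\kappa\in C_0^\infty(\mathbb R)$ equal to 1 near 0. Multiply by $\kappa(\langle p\rangle/n)$, and also by $\kappa(|q|/n)$ if $Q=\mathbb R^3$, in each variable. By (2.1), the derivatives of these factors along $\mathcal L$ are $O((\Phi+\langle p\rangle)/n)$. Since $\int(\Phi+\langle p\rangle)f\le C$, we can let $n\to\infty$. ∎

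## 3 Localization

### 3.1 Dyadic partition in the momentum

The letters $R,U,S$ always denote elements of $\{1,2,4,\dots\}$. Set
$$\Sigma_R=\{R\le\langle p\rangle<2R\},\qquad \tilde\Sigma_R=\{R/2\le\langle p\rangle<4R\},$$
$$m_R(t)=\int_{\tilde\Sigma_R}f\,dx,\qquad e_R(t)=\int_{\tilde\Sigma_R}\Phi f\,dx,\qquad J_R(t)=\iint_{x\in\Sigma_R,\ \langle p'\rangle<2R}\frac{ff'}{r^2}\,dx\,dx'.$$
Thus $J_R$ counts the interactions of the shell $\Sigma_R$ with itself and with the slower shells. From the definitions and (2.3),
$$\sum_RR^km_R\le C_kM_k,\qquad m_R\le CR^{-2},\qquad J_R\le CR^{4/3}m_R.\tag{3.1}$$

**Proposition 3.1.** *Let $(\omega_R)$ be a positive nondecreasing sequence with $\omega_{2R}\le C_0\omega_R$. Then*
$$\sum_R\omega_Re_R\le2(C_0+2)\sum_R\omega_RJ_R.$$

*Proof.* Each $\tilde\Sigma_R$ is the union of at most three consecutive shells. The left-hand side is therefore at most
$$(C_0+2)\sum_{R,U}\omega_R\iint_{\Sigma_R\times\Sigma_U}\frac{ff'}{r^2}.$$
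The integral is symmetric in $(R,U)$, and $\omega_R\le\omega_{\max(R,U)}$. The double sum is thus at most twice its part $U\le R$. ∎

### 3.2 Partition according to the relative momentum

Let $\varepsilon\in(0,1)$ be a small number. It will be fixed in Subsection 5.1 in terms of the geometry alone, and the constants $C$ may depend on it.

If $x\in\Sigma_R$ and $x'\in\Sigma_U$ lie above one chart and $|p-p'|<2S$, then
$$R\le1+C|p'|+C|p-p'|\le C(U+S).$$
Hence $\max(U,S)\ge c_1R$ for a fixed $c_1>0$. We call $(U,S)$ *admissible* for $R$ when
$$U\le R,\qquad \tfrac12R^{3/8}<S\le4\Gamma R,\qquad \max(U,S)\ge c_1R.$$
For an admissible pair we put
$$\mu=\min(U,S),\qquad \Lambda=\mu^{-5/2},\qquad h=\varepsilon S/R.$$
We have
$$US\ge c_1\mu R,\qquad \sum_{S:\ (U,S)\text{ admissible}}\mu^{1/2}\le CU^{1/2}.\tag{3.2}$$
For the second bound, the terms with $S\le U$ form a geometric sum. The others satisfy $c_1R\le S\le4\Gamma R$, so their number is bounded.

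Define
$$\mathcal A^a_{R,U,S}=\{(x,x')\in\Sigma_R\times\Sigma_U:\ q\in K_a,\ q'\in\Omega_a,\ |q-q'|\le h,\ S\le|p-p'|<2S\},$$
$$J^a_{R,U,S}(t)=\iint_{\mathcal A^a_{R,U,S}}\frac{ff'}{\Lambda^2+|q-q'|^2}\,dx\,dx'.$$

**Proposition 3.2.** *For every $R$,*
$$J_R\le CR^{1/2}m_R+C\sum_a\ \sum_{(U,S)\text{ admissible}}J^a_{R,U,S}.$$

*Proof.* Fix $a$ and consider the pairs in the definition of $J_R$ with $q\in K_a$. Choose $c$ so that $r<c\varepsilon R^{-5/8}$ implies $q'\in\Omega_a$ and $|q-q'|\le\frac\varepsilon2R^{-5/8}$.

By the first bound of (2.3), the pairs with $r\ge c\varepsilon R^{-5/8}$ contribute at most $CR^{1/2}m_R$. Among the others, those with $|p-p'|<R^{3/8}$ also contribute at most $CR^{1/2}m_R$. This follows from the third bound of (2.3) with $V=CR^{9/8}$.

Every remaining pair belongs to $\mathcal A^a_{R,U,S}$ for some admissible $(U,S)$, because $h\ge\frac\varepsilon2R^{-5/8}$. On this set,
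$$\frac1{|q-q'|^2}\le\frac{1_{|q-q'|\le\Lambda}}{|q-q'|^2}+\frac2{\Lambda^2+|q-q'|^2}.$$
For fixed $x$ and $q'$, the momentum $p'$ ranges over a set of volume at most $C\mu^3$. By the second bound of (2.3), the first term contributes at most $C\mu^3\Lambda m_R=C\mu^{1/2}m_R$. By (3.2), these contributions add up to at most $CR^{1/2}m_R$. ∎

### 3.3 A grid depending on the shells, and freezing of the metric

Fix $a$, $R$ and an admissible pair $(U,S)$. Consider the grid points $q_n=hn$, $n\in\mathbb Z^3$, such that $|q_n-q|_\infty\le h$ for some $q\in K_a$. Since $h\le4\Gamma\varepsilon$, the cells
$$\mathcal C_n=q_n+h(-3,3)^3$$
lie in $\Omega_a$ when $\varepsilon$ is small. Each point belongs to at most $6^3$ cells.

Take $\psi\in C_0^\infty((-3,3)^3;[0,1])$ equal to 1 on $[-2,2]^3$, and $\theta\in C_0^\infty((\frac12,4);[0,1])$ equal to 1 on $[1,2]$. Set
$$\eta_n(x,x')=\theta\Big(\frac{\langle p\rangle}R\Big)\,\theta\Big(\frac{\langle p'\rangle}U\Big)\,\psi\Big(\frac{q-q_n}h\Big)\,\psi\Big(\frac{q'-q_n}h\Big).$$
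This function is Lipschitz and compactly supported in
$$Z_n=\{(x,x')\in\tilde\Sigma_R\times\tilde\Sigma_U:\ q,q'\in\mathcal C_n\}.$$
By construction,
$$\sum_n\eta_n\ge1\ \text{ on }\mathcal A^a_{R,U,S},\qquad \sum_n1_{Z_n}\le6^3\,1_{\tilde\Sigma_R\times\tilde\Sigma_U}.\tag{3.3}$$

On $Z_n$ we use the relative position, and the relative velocity computed with the metric frozen at $q_n$:
$$y=q-q',\qquad w=g^{-1}(q_n)(p-p').$$

**Proposition 3.3.** *There is a constant $C_1$, independent of $\varepsilon$, such that almost everywhere on $Z_n$*
$$|\mathbb Ly-w|\le C_1\varepsilon S,\qquad |\mathbb Lw|\le C(R^2+\Phi+\Phi'),\qquad |\mathbb L\eta_n|\le C\Big(\frac{R^2}S+\frac\Phi S+\frac{\Phi'}U\Big).$$

*Proof.* On $Z_n$ we have $|p|,|p'|\le4\Gamma R$. Since $\mathbb Ly=g^{-1}(q)p-g^{-1}(q')p'$ and $g^{-1}$ is Lipschitz,
$$|\mathbb Ly-w|\le C_1hR=C_1\varepsilon S.$$
The geometric, magnetic and electric forces are bounded by $CR^2$, $CR$ and $C\Phi$ (or $C\Phi'$) respectively. This gives the second bound.

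Differentiating the factors $\psi$ costs $CR/h=CR^2/(\varepsilon S)$. By (2.1), the factors $\theta$ feel only the electric field. They cost $C\Phi/R\le C\Phi/S$ and $C\Phi'/U$. ∎

## 4 Euclidean Case

For two free particles in $\mathbb R^3$, the operator $\mathbb L$ acts on functions of $(y,w)$ as $w\cdot\partial_y$. We need a bounded function that increases along this flow, even when the velocity is slightly perturbed.

**Proposition 4.1.** *For all $s,\Lambda>0$ there is a smooth function $H(y,w)$ on $\mathbb R^3\times\mathbb R^3$ such that*
$$|H|+s|\partial_wH|\le\frac C{\Lambda s}$$
*with a universal constant $C$, and*
$$\tilde w\cdot\partial_yH(y,w)\ge\frac34\,\frac{1_{|w|_\infty\ge s}}{\Lambda^2+|y|^2}\qquad\text{whenever }|\tilde w-w|\le s/4.$$

*Proof.* Let $\chi$ be smooth, odd and nondecreasing, with $\chi=0$ on $[-\frac12,\frac12]$ and $\chi=1$ on $[1,\infty)$. Put
$$H(y,w)=\frac1{\Lambda s}\sum_{i=1}^3\chi\Big(\frac{w^i}s\Big)\arctan\frac{y^i}\Lambda.$$
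The upper bounds are immediate. Moreover
$$\tilde w\cdot\partial_yH=\frac1s\sum_{i=1}^3\frac{\chi(w^i/s)\,\tilde w^i}{\Lambda^2+(y^i)^2}.$$
If $\chi(w^i/s)\ne0$, then $|w^i|>s/2$ and $\tilde w^i$ has the sign of $w^i$. So every term is nonnegative. If $|w^i|\ge s$, the corresponding numerator is at least $3s/4$. ∎

## 5 Final proof of Theorem 1.2

We first compare each cell with the Euclidean model. We then sum over the cells, over the pairs $(U,S)$, and finally over the shells.

### 5.1 Estimate on one shell

Choose $c_0>0$ such that $|g^{-1}(q)\xi|_\infty\ge c_0|\xi|$ for all $\xi\in\mathbb R^3$, in every chart. We now fix $\varepsilon$, small enough for Subsection 3.3 and such that $C_1\varepsilon\le c_0/4$.

**Proposition 5.1.** *For every $R$ and every $T<T_*$,*
$$\int_0^TJ_R\,dt\le CR^{-1/2}\big(m_R(0)+m_R(T)\big)+C\int_0^T\Big(R^{1/2}m_R+R^{-3/2}e_R+\frac{m_R}R\sum_{U\le R}U^{3/2}e_U\Big)dt.$$

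*Proof.* Fix $a$ and an admissible pair $(U,S)$. Let $H$ be given by Proposition 4.1 with $s=c_0S$ and $\Lambda=\mu^{-5/2}$, and set $\Psi_n=\eta_nH(y,w)$. Then
$$\mathbb L\Psi_n=\eta_n\,(\mathbb Ly)\cdot\partial_yH+\eta_n\,(\mathbb Lw)\cdot\partial_wH+H\,\mathbb L\eta_n.$$
By Proposition 3.3 we can take $\tilde w=\mathbb Ly$ in Proposition 4.1. Also $|p-p'|\ge S$ implies $|w|_\infty\ge s$. Therefore
$$\mathbb L\Psi_n\ge\frac34\,\eta_n\frac{1_{|p-p'|\ge S}}{\Lambda^2+|q-q'|^2}-\frac C{\Lambda S}\Big(\frac{R^2}S+\frac\Phi S+\frac{\Phi'}\mu\Big)1_{Z_n},\qquad |\Psi_n|\le\frac C{\Lambda S}1_{Z_n}.$$
Insert $\Psi_n$ in (2.4) and sum over $n$, using (3.3). This gives
$$\begin{aligned}\int_0^TJ^a_{R,U,S}\,dt\le{}&\frac C{\Lambda S}\big((m_Rm_U)(0)+(m_Rm_U)(T)\big)\\&+C\int_0^T\Big(\frac{m_U}{\Lambda S^2}\,(R^2m_R+e_R)+\frac{m_Re_U}{\Lambda S\mu}\Big)dt.\end{aligned}\tag{5.1}$$

From $m_U\le CU^{-2}$, $US\ge c_1\mu R$ and $S\le4\Gamma R$ we get
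$$\frac{m_U}{\Lambda S^2}\le\frac{C\mu^{5/2}}{U^2S^2}\le\frac{C\mu^{1/2}}{R^2},\qquad \frac{m_U}{\Lambda S}\le\frac{C\mu^{1/2}}R,\qquad \frac1{\Lambda S\mu}=\frac{\mu^{3/2}}S\le\frac{C\mu^{1/2}U}R.$$
The right-hand side of (5.1) is thus at most
$$C\mu^{1/2}\Big(\frac{m_R(0)+m_R(T)}R+\int_0^T\Big(m_R+\frac{e_R}{R^2}+\frac UR\,m_Re_U\Big)dt\Big).$$
Sum over $S$ by (3.2), then over $U\le R$ and over $a$. Proposition 3.2 ends the proof. ∎

### 5.2 Summation over the shells

Set
$$D_k(t)=\sum_RR^{k-1}e_R(t),\qquad \mathsf M_k(T)=\sup_{t\le T}M_k(t).$$
For $k\ge1$ we have $\int\langle p\rangle^{k-1}\Phi f\,dx\le C_kD_k$.

**Proposition 5.2.** *For every $k\ge5/2$ and every $T<T_*$,*
$$\int_0^TD_k\,dt\le C_k(1+T)\,\mathsf M_{k-1/2}(T).$$

*Proof.* We may assume that the right-hand side is finite. For $L\ge1$ put
$$\omega_R=\min(R,L)^{k-1},\qquad D(t)=\sum_R\omega_Re_R(t).$$
By Proposition 2.1, $D\le CL^{k-1}$, so $\int_0^TD\,dt$ is finite.

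Apply Proposition 3.1 with $C_0=2^{k-1}$, and let $R_0$ be a large dyadic number. For $R<R_0$ use the last bound of (3.1). For $R\ge R_0$ use Proposition 5.1. We obtain, with constants independent of $L$,
$$\int_0^TD\,dt\le C_{k,R_0}(1+T)\,\mathsf M_{k-1/2}(T)+C_kR_0^{-3/2}\int_0^TD\,dt+C_k\int_0^TW\,dt,\tag{5.2}$$
where
$$W=\sum_{R\ge R_0}\frac{\omega_R}R\,m_R\sum_{U\le R}U^{3/2}e_U.$$

First let $k=5/2$. The sequence $\omega_RR^{-3/2}$ is then nonincreasing, so $\omega_RU^{3/2}\le\omega_UR^{3/2}$ for $U\le R$. Hence
$$W\le D\sum_{R\ge R_0}R^{1/2}m_R\le CR_0^{-3/2}D.$$
For $R_0$ large, the last two terms of (5.2) are absorbed by the left-hand side. Letting $L\to\infty$ proves the case $k=5/2$. In particular $\int_0^TD_{5/2}\,dt\le C(1+T)$.

Now let $k>5/2$. Then $W\le C_kM_{k-2}D_{5/2}$, and the previous case gives
$$\int_0^TW\,dt\le C_k(1+T)\,\mathsf M_{k-1/2}(T).$$
Take $R_0$ large, depending on $k$, to absorb the middle term of (5.2). Then let $L\to\infty$. ∎

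The case $k=5/2$ is statement (i) of Theorem 1.2.

### 5.3 Propagation of moments

Let $k>2$, $M_k(0)<\infty$ and $L>P\ge1$. Use Proposition 2.2 with $\omega(s)=(\min(s,L)^k-P^k)_+$, and let $L\to\infty$. By (2.1),
$$\int_X(\langle p\rangle^k-P^k)_+f(T)\,dx\le M_k(0)+C_k\int_0^T\!\!\int_{\langle p\rangle\ge P}\langle p\rangle^{k-1}\Phi f\,dx\,dt.$$
Since $\langle p\rangle^k\le(\langle p\rangle^k-P^k)_++P^{k-2}\langle p\rangle^2$, it follows that
$$M_k(T)\le M_k(0)+CP^{k-2}+C_k\int_0^T\!\!\int_{\langle p\rangle\ge P}\langle p\rangle^{k-1}\Phi f\,dx\,dt.\tag{5.3}$$

If $2<k\le5/2$, then by (1.3) the last term is at most $C_kP^{k-5/2}(1+T)$. The choice $P=(1+T)^2$ gives (iii).

If $k>5/2$, take $P=1$ in (5.3). Proposition 5.2 yields
$$\mathsf M_k(T)\le M_k(0)+C+C_k(1+T)\,\mathsf M_{k-1/2}(T).$$
As $M_{k-1/2}(0)\le M_k(0)$, statement (iii) follows by induction in steps of $1/2$.

### 5.4 Conservation of the energy

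We return to the original manifold $Q$. Functions of $\langle p\rangle$ and Lipschitz functions of $(q,q')$ extend to functions of the same kind on the double, invariant under $\iota$ in each variable. Proposition 2.2 therefore applies to them on $Q$.

By (1.3), the function $\langle p\rangle r^{-2}ff'$ is integrable on $(0,T)\times X\times X$. In particular the work of the field,
$$\mathcal P=\int_0^T\!\!\int_Xg^{ij}p_iE_j\,f\,dx\,dt,$$
is an absolutely convergent integral.

The choice $\omega=1$ shows that the mass is constant. The choice $\omega(s)=\frac12\min(s,L)^2$, with $L\to\infty$ and dominated convergence, then gives
$$\Big[\frac12\int_X|p|_q^2f\,dx\Big]_0^T=\mathcal P.$$

Let $\zeta$ be smooth, equal to 0 on $[0,1]$ and to 1 on $[2,\infty)$, and set $G^{(n)}=\zeta(nr)G$. This kernel is symmetric, bounded and Lipschitz, and it satisfies (1.1) uniformly in $n$. By (2.4) and symmetry,
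$$\Big[\frac12\iint G^{(n)}ff'\,dx\,dx'\Big]_0^T=\int_0^T\!\!\iint g^{ij}(q)\,p_i\,\partial_{q^j}G^{(n)}\,ff'\,dx\,dx'\,dt.$$
On the right, the integrand is dominated by $C\langle p\rangle r^{-2}ff'$, and the integral tends to $-\mathcal P$. On the left, it is dominated by $C(1+r^{-2})ff'$, which is integrable at each time by Proposition 2.1. The potential energy therefore changes by $-\mathcal P$. This proves (ii) and completes the proof of Theorem 1.2. ∎

## 6 Consequences of Theorem 1.2

### 6.1 Bounded fields and bounded supports

We prove Corollary 1.3(b). If $M_k(0)<\infty$ with $k>6$, then (iii) and (2.2) bound $\rho$ in $L^1\cap L^s$ on bounded time intervals, with $s=(k+3)/3>3$. By Hölder's inequality $\Phi$, and hence $E$, is bounded on these intervals.

If $f_0$ has bounded momentum support, all the moments are locally bounded in time. Proposition 2.2, with $\omega(s)=\min(s,L)^k$ and $L\to\infty$, shows that $M_k$ is absolutely continuous and
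$$\frac{dM_k}{dt}\le k\|E\|_{L^\infty}M_{k-1}\le k\|E\|_{L^\infty}M_k^{1-1/k}M_0^{1/k}.$$
Thus
$$M_k(T)^{1/k}\le M_k(0)^{1/k}+M_0^{1/k}\int_0^T\|E\|_{L^\infty}\,dt.$$
Letting $k\to\infty$ bounds $\langle p\rangle$ on the support of $f(T)$. Since $f\le N$, the density $\rho$ is bounded as well. ∎

### 6.2 Smooth solutions on closed manifolds

We prove Corollary 1.3(c), on a bounded time interval. By (b), any weak solution has compact support and a bounded density. Elliptic regularity then makes $E$ log-Lipschitz in $q$ and bounded in $W^{1,2}$, uniformly in time.

We use two standard facts. A log-Lipschitz vector field has a flow that is locally Hölder continuous, together with its inverse [BCD, Chapter 3]. Bounded, compactly supported solutions of a transport equation with a divergence-free field in $L^1_tW^{1,1}_{\mathrm{loc}}$ are determined by their initial value [DiLi].

It follows that $f(t)$ is $f_0$ composed with the inverse flow of $\mathcal L$. So $\rho$ is bounded in $C^\alpha$ for some $\alpha\in(0,1)$. If $\rho$ is bounded in $C^{m,\alpha}$, Schauder's estimates bound $E$ in $C^{m+1,\alpha}$. The flow, $f$ and $\rho$ are then bounded in $C^{m+1,\alpha}$. By induction $f$ is smooth in $x$, and the equation gives smoothness in time.

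Two such solutions satisfy
$$(\partial_t+\mathcal L)(f-\tilde f)=-(E-\tilde E)_i\,\partial_{p_i}\tilde f.$$
Their supports are bounded, so $\|E-\tilde E\|_{L^\infty}$ is at most a constant times $\|f-\tilde f\|_{L^\infty}$. Gronwall's lemma along the characteristics gives $f=\tilde f$. ∎

## Appendix A. Existence of weak solutions

We prove Corollary 1.3(a) by the usual regularization. Constants here may depend on $f_0$.

If there is a boundary, we work on $\hat Q$ with the kernel $\frac12G(\pi q,\pi q')$, where $\pi:\hat Q\to Q$ is the folding map. All approximations are then chosen $\iota$-invariant, and $r$ stands for $r(\pi q,\pi q')$. An invariant solution on the double restricts to a weak solution on $Q$, because the invariant extension of an admissible test function is Lipschitz.

We choose smooth approximations of the data as follows.

- The metrics $g_n$ tend uniformly to $g$. Their first derivatives, and the 2-forms $B_n$, converge boundedly almost everywhere to $\partial g$ and $B$.
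- The functions $f_{0,n}\ge0$ are compactly supported and uniformly bounded, and tend to $f_0$ in $L^1(\langle p\rangle^2dx)$.
- The kernels $G_n$ are obtained by mollifying the kernels $G^{(n)}$ of Subsection 5.4 at a scale much smaller than $1/n$, and symmetrizing. They satisfy (1.1) uniformly, and $\partial_qG_n\to\partial_qG$ in $L^1_{\mathrm{loc}}$.

The regularized system has a smooth bounded electric field. The fixed point argument on characteristics [Dob] gives a global smooth solution $f_n$. It conserves the mass, the $L^\infty$ norm and the regularized energy. By the Hardy–Littlewood–Sobolev inequality, interpolation and (2.2),
$$\Big|\iint G_nf_nf_n'\Big|\le C\|\rho_n\|_{6/5}^2\le C\|\rho_n\|_1^{7/6}\|\rho_n\|_{5/3}^{5/6}\le C\Big(\int\langle p\rangle^2f_n\,dx\Big)^{1/2}.$$
So the second moment is bounded uniformly in $n$ and $t$, whatever the sign of $G$.

The fields $E_n(t)$ are then bounded in $L^1_{\mathrm{loc}}$, and $t\mapsto\int\varphi f_n\,dx$ is uniformly Lipschitz for each $\varphi\in C_0^1$. Along a subsequence, $f_n(t)\to f(t)$ weakly-$*$ in $L^\infty$ for every $t$. The bound on the second moment gives $\rho_n(t)\to\rho(t)$ weakly in $L^{5/3}$.

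Let $K\subset Q$ be compact. The functions
$$q'\mapsto\int_K|\partial_qG_n-\partial_qG|\,d\mathrm{vol}(q)$$
are uniformly bounded and tend to 0 in $L^1(K)$, hence in $L^{5/2}(K)$. The compact operators $L^{5/3}(K)\to L^1(K)$ with kernels $\partial_qG_n$ therefore converge in norm. In $\mathbb R^3$, the contribution of distant points $q'$ is uniformly small by (1.1). Hence $E_n(t)\to E(t)$ in $L^1_{\mathrm{loc}}$ for every $t$.

All the coefficients of the equation thus converge in $L^1_{\mathrm{loc}}$, while $f_n(t)$ converges weakly-$*$. Dominated convergence in time gives (1.2) for $f$. ∎
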